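\documentclass[reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
\newtheorem{cor}[Th]{Corollary}
\newtheorem{definition}[Th]{Definition}
\newtheorem{remark}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Am}{\mathcal{A}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\Met}{\mathcal{M}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Dimers and the metallic phase of the random hopping model}
\author{Claude}
\date{Autonomous unpublished manuscript}

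\begin{abstract}
We study the Hamiltonian with random positive hopping amplitudes on the honeycomb lattice, at energy zero. Gade and Wegner predicted that two-dimensional models of this kind have a metallic phase. We prove that such a phase exists for disorder of any strength. Rescale the hoppings in two of the three lattice directions, and average the Kubo conductivity tensor over a shrinking window of these anisotropies. The result is finite and positive definite on a set of anisotropies of area at least $\pi^2/2$, which is the area for the clean lattice. Its determinant obeys an exact sum rule and never exceeds the clean value.

Moreover, for independent hoppings with a bounded density we show that the last inequality is strict almost everywhere. As a consequence, the surface tension of the dimer model with independent weights violates the Monge--Amp\`ere equation at almost every slope, however weak the disorder. Both proofs use the primitive of the product of two discrete holomorphic functions.
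\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf Random hopping model.}
The scaling theory of localization~\cite{AALR} predicts that in two dimensions arbitrarily weak disorder turns a conductor into an insulator. Sublattice symmetry provides an exception. Take a bipartite lattice, let the hopping amplitudes along its edges be random, and put no potential on the sites. Gade and Wegner~\cite{GW,Gade} predicted that at energy zero such a model has a metallic phase, with positive and finite conductivity. Motrunich, Damle and Huse~\cite{MDH} described this phase at strong disorder by means of random dimers. See~\cite{EM} for a review.

The closest rigorous results are topological. Germinet, Klein and Schenker~\cite{GKS} proved that random Landau Hamiltonians have a delocalized energy near each Landau level. For models with sublattice symmetry, the relevant invariants are studied by Schulz-Baldes and Stoiber~\cite{SBS}. Arguments of this type show that localization fails somewhere between two insulators with different invariants. They do not distinguish a metallic phase from a single critical value of the parameter, and they do not estimate the conductivity. We know of no earlier proof that a two-dimensional lattice Hamiltonian with independent disorder has a positive finite conductivity on a set of parameters of positive measure.

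We work on the honeycomb lattice. It has black vertices $u_x$ and white vertices $v_x$, where $x\in\Z^2$, and we write $x(a)$ for the index of a vertex $a$. Put $e_0=0$, $e_1=(1,0)$, $e_2=(0,1)$. The vertex $v_x$ is joined to $u_{x+e_j}$ by an edge of \emph{type} $j\in\{0,1,2\}$, which has a weight $t_j(x)>0$. For an \emph{anisotropy} $B=(B_1,B_2)\in\R^2$ put $B_0=0$ and
\[
K_B(v_x,u_{x+e_j})=e^{B_j}t_j(x),\qquad
\Ham_B=\begin{pmatrix}0&K_B\\K_B^{T}&0\end{pmatrix},\qquad
\Gr_\eta=(\Ham_B-i\eta)^{-1}.
\]
The Kubo conductivity tensor at energy zero and damping $\eta>0$ is, in units of $2e^2/h$,
\begin{equation}\label{kubo}
\sigma_\eta(B)=\eta^2\sum_{a\in\{u_0,v_0\}}\ \sum_{a'}\ x(a')\otimes x(a')\ \E|\Gr_\eta(a,a')|^2 ,
\end{equation}
see~\cite{AG}. In two dimensions the determinant of the conductivity does not depend on the choice of linear coordinates, so nothing is lost by using lattice ones. Fix a continuous, compactly supported probability density $\varphi$ on $\R^2$ and set
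\begin{equation}\label{sigma}
\sigma(B)=\lim_{r\downarrow0}\ \lim_{\eta\downarrow0}\int\sigma_\eta(B+rB')\,\varphi(B')\,dB'.
\end{equation}
The \emph{metallic set} $\Met$ consists of those $B$ for which this limit exists and is positive definite.

For the clean lattice $t\equiv1$, let $\Met_0$ be the set of $B$ such that $1,e^{B_1},e^{B_2}$ are the sides of a triangle. It has area $\pi^2/2$. One has $\sqrt{\det\sigma}=1/\pi$ on $\Met_0$, which is the minimal conductivity of graphene, and $\sigma=0$ outside its closure.

\bigskip

\noindent{\bf Dimer model.}
Since the weights are positive, $K_B$ is a Kasteleyn matrix, and $B$ is the magnetic field of the dimer model. For periodic weights Kenyon, Okounkov and Sheffield~\cite{KOS} showed that the spectral curve is a Harnack curve. They deduced that the surface tension $\tau$ satisfies $\det D^2\tau=\pi^2$ away from finitely many slopes. With independent random weights the model is expected to be in a different, glassy phase at every temperature~\cite{ZLH}. Rigorous results in this direction concern special families of weights~\cite{BPZ,DVP}.

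Our tool comes from the work of Russkikh~\cite[Section~3.2]{Rus}. Given a discrete holomorphic function $F$ on black vertices and another one, $G$, on white vertices, the product $FG$ has a primitive, and this primitive has no local extrema. In~\cite{Rus} the primitive is the expected double-dimer height function. The same construction appears in the theory of T-graphs~\cite{KS} and of t-embeddings~\cite{KLRR,CLR}; see~\cite{Gal,BLR} for recent developments. We apply it to Bloch functions taken at two \emph{different} points of the spectral curve.

\bigskip

\noindent{\bf Main results.}
We assume throughout that
\begin{enumerate}
\item[($\spadesuit$)] the field $(t_j(x))$ is stationary, every nonzero translation acts on it ergodically, and $|\log t_j(x)|\le\beta$ for a constant $\beta$.
\end{enumerate}
The constant $\beta$ may be arbitrarily large.

\begin{Th}\label{th-metal}
For almost every $B$ the limit~\eqref{sigma} exists, is finite, and does not depend on $\varphi$. It satisfies
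\[
\det\sigma(B)\le\frac1{\pi^2}\quad\text{almost everywhere},\qquad\int_{\R^2}\det\sigma(B)\,dB=\frac12 .
\]
In particular, $\Met$ has area at least $\pi^2/2$. As $\beta\to0$, the function $\pi^2\det\sigma$ converges in $L^1(\R^2)$ to the indicator of $\Met_0$.
\end{Th}

For comparison, in the one-dimensional version of the model the measure $\sigma_\eta(B)\,dB$ converges to a single atom. The next theorem shows that the metal in Theorem~\ref{th-metal} is not produced by the averaging in~\eqref{sigma}. Let $Q_L=\{0,\dots,L-1\}^2$, and let $\Ham_B^L$ be the Hamiltonian on the whole lattice obtained by repeating the weights in $Q_L$ periodically. In an insulator its spectral bands are expected to be exponentially thin; this is the criterion of Edwards and Thouless~\cite{ET}.

\begin{Th}\label{th-point}
$1$. For every sequence $L_n\to\infty$ and almost every $B$,
\[
\limsup_{n\to\infty}\ \PP\bigl[\,0\in\operatorname{spec}\Ham_B^{L_n}\bigr]\ \ge\ \pi^2\det\sigma(B).
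\]
$2$. At every $B\in\Met$ the localization bound of Aizenman and Molchanov~\cite{AM} fails at energy zero. That is, there are no $\gamma\in(0,1)$ and $C,\mu>0$ such that, for all $a,a'$ and all $\eta\in(0,1)$,
\begin{equation}\label{AMbound}
\E|\Gr_\eta(a,a')|^\gamma\le Ce^{-\mu|x(a)-x(a')|}.
\end{equation}
\end{Th}

For independent weights the clean value of the conductivity is almost never attained.

\begin{Th}\label{th-strict}
Assume in addition that the variables $\log t_j(x)$ are independent and have bounded densities. Then $\det\sigma(B)<1/\pi^2$ for almost every $B$. In particular, the area of $\Met$ is strictly greater than $\pi^2/2$.
\end{Th}

This is similar in spirit to Kotani's theorem on non-deterministic potentials~\cite{Kot}, although the proof is different. In the language of dimers we obtain the following. Let $\triangle=\operatorname{conv}\{e_0,e_1,e_2\}$ be the triangle of slopes.

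\begin{cor}\label{cor-dimers}
The quenched surface tension $\tau$ is strictly convex in the interior of $\triangle$, where it satisfies $\det D^2\tau\ge\pi^2$ in the sense of Alexandrov. In the setup of Theorem~\ref{th-strict}, one has $\det D^2\tau>\pi^2$ at almost every slope.
\end{cor}

Let us state what is not proved. We do not identify the set $\Met$, and in particular we do not show that it contains the isotropic point $B=0$. We do not show that $\sigma_\eta(B)$ converges at a fixed $B$. Hoppings with random signs are not covered.

\bigskip

\noindent{\bf Organization of the paper.}
Section~\ref{S2} fixes the notation and collects the standard facts that we use. In Section~\ref{S3} the primitive of the product gives a Monge--Amp\`ere bound for periodic weights. In Section~\ref{S4} we identify the conductivity with the Hessian of the dimer free energy and prove Theorems~\ref{th-metal} and~\ref{th-point}. Section~\ref{S5} uses the primitive a second time, to prove Theorem~\ref{th-strict}. Section~\ref{S6} treats the surface tension.

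\section{Definitions and basic facts}\label{S2}

\subsection{Discrete holomorphic functions and the primitive of their product}
We identify the faces of the lattice with the points of $\Z^2$. The vertex $u_x$ is then dual to the triangle $\{x,x+e_1,x+e_2\}$, and $v_x$ to the triangle $\{x+e_1,x+e_2,x+e_1+e_2\}$. Dual edges are oriented counterclockwise around black triangles, so those of types $0,1,2$ are the vectors $e_2-e_1$, $-e_2$, $e_1$.

A \emph{flow} is a function $\phi$ on edges whose three values at every vertex add up to zero. It has a \emph{primitive} $H$ on faces, whose increment along each oriented dual edge is the corresponding value of $\phi$. We extend $H$ affinely to the triangles. Let $\phi,\phi'$ be flows with primitives $H,H'$, and let $\phi_j,\phi'_j$ be their values on the edge of type $j$ at a vertex $a$. For $a$ of either colour,
\begin{equation}\label{area}
[\phi,\phi']_a:=\phi_1\phi_2'-\phi_2\phi_1'=2\int_{a}dH\wedge dH' ,
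\end{equation}
where the integral is over the triangle dual to $a$. This expression is invariant under cyclic permutations of the types.

\begin{definition}
Let $K=K_0$. A function $F$ on black vertices is discrete holomorphic at $v$ if $(KF)(v)=0$. A function $G$ on white vertices is discrete holomorphic at $u$ if $(K^TG)(u)=0$. Their product is the function on edges
\[
FG\,(vu)=G(v)K(v,u)F(u).
\]
\end{definition}

The product is a flow as soon as $G$ is discrete holomorphic everywhere and $F$ is discrete holomorphic on the support of $G$.

\subsection{Periodic weights}\label{periodic}
Let the weights be $L\Z^2$-periodic. A function has \emph{multipliers} $p=(z,w)$ if the translations by $Le_1$ and $Le_2$ multiply it by $z$ and $w$.

\begin{lemma}\label{mult}
A flow with multipliers $(z,w)\ne(1,1)$ has a primitive with the same multipliers.
\end{lemma}

\begin{proof}
Suppose that $z\neq1$. The function $H(y+Le_1)-zH(y)$ is constant, and we can make it zero by adding a constant to $H$. Then $H(y+Le_2)-wH(y)$ is a constant function with first multiplier $z$, so it vanishes.
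\end{proof}

Let $K(p)$ be the $L^2\times L^2$ matrix by which $K$ acts on functions with multipliers $p$. By Kasteleyn's theorem (see~\cite{KOS}),
\[
P(z,w):=\det K(z,w)=\sum_{k\in L\triangle\cap\Z^2}\pm Z_k\,z^{k_1}w^{k_2},
\]
where $Z_k$ is the total weight of the dimer covers of the $L\times L$ torus with $Lk_1$ edges of type $1$ and $Lk_2$ edges of type $2$. The \emph{spectral curve} is $\Cu=\{P=0\}\subset(\mathbb{C}^*)^2$. For each $p\in\Cu$ there are nonzero discrete holomorphic functions $F$ and $G$ with multipliers $p$ and $p^{-1}$, respectively.

The \emph{amoeba} $\Am$ is the image of $\Cu$ under $\Log(z,w)=(\log|z|,\log|w|)$. The \emph{Ronkin function} $R(b)$ is the mean of $\log|P|$ over the torus $\Log^{-1}(b)$. It is convex, its gradient lies in $L\triangle$, and it is locally affine outside $\Am$, see~\cite{PR}. The matrix $K_B$ is obtained from $K$ by conjugation with $e^{B\cdot x}$. Therefore, by the Bloch decomposition,
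\begin{equation}\label{spec}
0\in\operatorname{spec}\Ham_B\quad\Longleftrightarrow\quad LB\in\Am .
\end{equation}
Let $Z^{\mathrm{tor}}_L(B)=\sum_kZ_ke^{LB\cdot k}$ be the partition function of the torus. Mahler's inequality~\cite{Mah} gives $Z_ke^{b\cdot k}\le4^Le^{R(b)}$, and the triangle inequality gives $e^{R(LB)}\le Z_L^{\mathrm{tor}}(B)$. Hence
\begin{equation}\label{mahler}
R(LB)=\log Z^{\mathrm{tor}}_L(B)+O(L).
\end{equation}

\subsection{Convex functions}\label{convex}
We write $|U|$ for the Lebesgue measure of $U$. The Monge--Amp\`ere measure of a convex function $\Phi$ is $\MA(\Phi)(U)=|\partial\Phi(U)|$, where $\partial\Phi$ is the subdifferential. We use the following facts, see~\cite{Fig,McC}.
\begin{enumerate}
\item[$\rhd$] If $\Phi_n\to\Phi$ locally uniformly, then $\MA(\Phi_n)\to\MA(\Phi)$ vaguely.
\item[$\rhd$] $\Phi$ is twice differentiable almost everywhere. The pointwise Hessian is the density of the absolutely continuous part of the measure $D^2\Phi$. Its determinant is the density of the absolutely continuous part of $\MA(\Phi)$.
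\item[$\rhd$] If the Hessian at $B$ is invertible, then the Legendre transform of $\Phi$ has the inverse Hessian at $\nabla\Phi(B)$.
\item[$\rhd$] In dimension two, if $\MA(\Phi)$ is bounded below by a positive multiple of the Lebesgue measure on an open convex set, then $\Phi$ is strictly convex there.
\end{enumerate}

\section{The Monge--Amp\`ere bound for periodic weights}\label{S3}

In this section the weights are deterministic and $L\Z^2$-periodic. Our aim is Proposition~\ref{MAbound}. It is known, with equality, from the Harnack property~\cite{KOS} and the theory of amoebas~\cite{MR,PR}. We derive it directly from the maximum principle for the primitive.

\subsection{The maximum principle}
The following is the honeycomb version of the observation made in~\cite[Section~3.2]{Rus}.

\begin{lemma}\label{maxpr}
If $F$ and $G$ are real discrete holomorphic functions without zeros, then the primitive of $FG$ has no local maximum.
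\end{lemma}

\begin{proof}
The six dual edges at a face are alternately incoming and outgoing. At a local maximum the six values of $FG$, which are nonzero, would alternate in sign, so their product would be negative. However, each vertex of the face lies on two of the six edges. The product is therefore a square times a product of weights.
\end{proof}

\begin{lemma}\label{generic}
For almost every choice of weights, $P$ is irreducible, and for all but finitely many $p\in\Cu$ the functions $F$ and $G$ associated with $p$ have no zeros.
\end{lemma}

\begin{proof}
At a smooth point of $\Cu$ the adjugate of $K(p)$ has rank one, with entries proportional to $F(u)G(v)$. So it suffices that $P$ be irreducible and divide no entry of the adjugate. Each way in which this can fail is an algebraic condition on the weights, and none of them occurs for $t\equiv1$. Indeed, in that case $P(\zeta^L,\omega^L)$ is, up to sign, the product of the $L^2$ distinct factors $1+\epsilon\zeta+\epsilon'\omega$ with $\epsilon^L=\epsilon'^L=1$. Thus $P$ is reduced and $\Cu$ is the image of a line. Moreover, $F(u_x)=1/G(v_x)=\zeta^{x_1}\omega^{x_2}$.
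\end{proof}

Fix weights as in Lemma~\ref{generic}. A point of $\Cu$ is \emph{critical} if it is singular or if $\Log|_\Cu$ is not a local diffeomorphism there. Equivalently, $zP_z$ and $wP_w$ are linearly dependent over $\R$. Let $\Sigma$ be the image of the critical points under $\Log$. This is a closed set, semialgebraic of dimension at most one in the coordinates $e^{b_1},e^{b_2}$. Real points are critical, so the points of $\Cu$ over any $b\notin\Sigma$ form conjugate pairs.

Near a non-critical point we have $\log z=b_1+i\alpha_1(b)$ and $\log w=b_2+i\alpha_2(b)$. The real part of the identity $d\log z\wedge d\log w=0$ on $\Cu$ reads
\begin{equation}\label{jac}
d\alpha_1\wedge d\alpha_2=db_1\wedge db_2 .
\end{equation}

\begin{prop}\label{two}
Over each $b\notin\Sigma$ there is at most one pair of conjugate points of $\Cu$.
\end{prop}

\begin{proof}
Suppose that $p$ and $p'\notin\{p,\bar p\}$ lie over $b$. Let $F$ have multipliers $p$ and let $G$ have multipliers $1/p'$. The points $p,p'$ persist when $b$ is moved slightly. By Lemma~\ref{generic} and~\eqref{jac}, we may therefore assume that $F$ and $G$ have no zeros and that, for each of $p$ and $p'$, the numbers $\alpha_1,\alpha_2,\pi$ are rationally independent. Then for any unimodular $\lambda,\lambda'$ the functions $\re[\lambda F]$ and $\re[\lambda'G]$ have at most one zero in each orbit of $L\Z^2$. Hence they have finitely many zeros.

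The flows $FG$ and $F\bar G$ have multipliers $p/p'$ and $p/\bar p'$, which are unimodular and different from $(1,1)$. Let $H_1,H_2$ be the primitives given by Lemma~\ref{mult}. The function $|H_1|+|H_2|$ is periodic, so it attains its maximum at some face $y$. Choose $\lambda,\lambda'$ so that $\lambda\lambda'H_1(y)\ge0$ and $\lambda\bar\lambda'H_2(y)\ge0$. Then
\[
H=\re[\lambda\lambda'H_1+\lambda\bar\lambda'H_2]
\]
attains its global maximum at $y$. It is a primitive of $2\re[\lambda F]\re[\lambda'G]$, a flow that vanishes on finitely many edges only. So the connected set $Y$ of maximizers containing $y$ is finite, and $H$ is strictly smaller on the faces adjacent to $Y$.

Perturb $\lambda$ and $\lambda'$ slightly, so that $\re[\lambda F]$ and $\re[\lambda'G]$ have no zeros. The new primitive still has a local maximum in $Y$, which contradicts Lemma~\ref{maxpr}.
\end{proof}

\subsection{The Hessian of the Ronkin function}

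\begin{prop}\label{MAbound}
For all positive periodic weights, $\MA(R)(U)\le\pi^{-2}\,|U\cap\Am|$ for every Borel set $U$.
\end{prop}

\begin{proof}
The measure $\MA(R)$ vanishes outside $\Am$, so it is enough to bound it by $\pi^{-2}$ times the Lebesgue measure. This bound passes to limits and $R$ depends continuously on the weights. Hence we may assume the conclusion of Lemma~\ref{generic}.

Each torus $\Log^{-1}(b)$ contains finitely many zeros of $P$. Otherwise the irreducible curve $\Cu$ would be invariant under the reflection in this torus, and its Newton polygon $L\triangle$ would be centrally symmetric. By Jensen's formula,
\[
\partial_1R(b)=\frac1{2\pi}\int_0^{2\pi}\#\{z:\ |z|<e^{b_1},\ P(z,e^{b_2+i\theta})=0\}\,d\theta ,
\]
and similarly for $\partial_2R$. It follows that $R$ is continuously differentiable. It also follows that $\partial_1R$ and $\partial_2R$ are integer combinations of lengths of arcs with semialgebraic endpoints, divided by $2\pi$. So $\Sigma$ splits into finitely many points and arcs along which $\nabla R$ is smooth, and $\MA(R)(\Sigma)=0$.

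Near $b\notin\Sigma$ the integrand jumps by $\pm1$ at the argument $\alpha_2$ of each point of $\Cu$ over $b$. Thus $R$ is smooth there, and
\[
d(\partial_1R)=\frac1{2\pi}\sum\pm\,d\alpha_2,\qquad d(\partial_2R)=\frac1{2\pi}\sum\pm\,d\alpha_1,
\]
with the sums taken over these points, as in~\cite{PR}. By Proposition~\ref{two} each sum is empty or consists of two terms that agree up to sign. Now~\eqref{jac} gives $\det D^2R\le\pi^{-2}$.
\end{proof}

\section{Conductivity, free energy and the proofs of Theorems~\ref{th-metal} and~\ref{th-point}}\label{S4}

We return to random weights satisfying ($\spadesuit$). Put
\[
\Phi_\eta(B)=\tfrac12\,\E\bigl\langle\delta_{v_0},\log(\eta^2+K_BK_B^T)\,\delta_{v_0}\bigr\rangle,
\qquad\Phi(B)=\lim_{\eta\downarrow0}\Phi_\eta(B).
\]
The limit is monotone. Let $\Phi^L(B)=L^{-2}R(LB)$, where $R$ is the Ronkin function of the weights in $Q_L$ repeated periodically.

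\subsection{The Kubo formula}

\begin{lemma}\label{hessian}
For every $\eta>0$ one has $\sigma_\eta=D^2\Phi_\eta$.
\end{lemma}

\begin{proof}
Restrict $\Ham_B$ to the vertices with index in $Q_L$. Call the restriction $\Ham$, and put $\Gr=(\Ham-i\eta)^{-1}$. Fix $B'\in\R^2$. Let $X$ be the multiplication by $B'\cdot x(a)$, let $\chi$ be $+1$ on black and $-1$ on white vertices, and put $A=\chi X$. Replacing $B$ by $B+\theta B'$ replaces $\Ham$ by $e^{\theta A}\Ham e^{\theta A}$, and $\tr A=0$. Hence
\[
\frac{d^2}{d\theta^2}\Big|_{0}\log\bigl|\det(e^{\theta A}\Ham e^{\theta A}-i\eta)\bigr|
=\frac{d^2}{d\theta^2}\Big|_{0}\log\bigl|\det(\Ham-i\eta e^{-2\theta A})\bigr|
=\re\bigl[-4i\eta\tr(\Gr A^2)+4\eta^2\tr(\Gr A\Gr A)\bigr].
\]
We have $\chi\Gr\chi=-\Gr^*$ and $\im\Gr(a,a)=\eta\sum_{a'}|\Gr(a,a')|^2$. So the right-hand side equals
\[
4\eta^2\sum_{a,a'}(X_a^2-X_aX_{a'})\,|\Gr(a,a')|^2=2\eta^2\sum_{a,a'}(X_a-X_{a'})^2\,|\Gr(a,a')|^2 .
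\]
Divide by $2L^2$, take expectations and let $L\to\infty$. The normalized logarithm of the determinant tends to $\Phi_\eta$, by polynomial approximation of the logarithm. The Combes--Thomas estimate~\cite{AW} bounds $|\Gr(a,a')|$ by $C_\eta e^{-c_\eta|x(a)-x(a')|}$, uniformly in $L$ and locally uniformly in $B$. Therefore the second derivatives converge to~\eqref{kubo}, locally uniformly in $B$.
\end{proof}

\subsection{Convergence of the periodic approximations}
We have to exchange the limits $\eta\to0$ and $L\to\infty$. One inequality is general. The other uses the positivity of the weights, through a gluing argument of the kind used in~\cite{CKP}.

\begin{prop}\label{conv}
The function $\Phi$ is finite, and $\Phi^L\to\Phi$ locally uniformly in probability.
\end{prop}

\begin{proof}
A \emph{configuration} on a rectangle $Q\subset\Z^2$ is a set of disjoint edges whose white endpoints are exactly the $v_x$ with $x\in Q$. Call it \emph{complete} if it covers every black vertex whose three neighbours are among these. Let $Z_Q(B)$ be the total weight of the complete configurations, an edge of type $j$ having weight $e^{B_j}t_j(x)$. For $B$ in a compact set, $|\log Z_Q|\le C|Q|$, where $|Q|$ is the number of sites.

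The restriction of a complete configuration to a smaller rectangle is complete, so $\log Z_Q$ is subadditive in $Q$. By the subadditive ergodic theorem~\cite{AK},
\begin{equation}\label{sub}
L^{-2}\log Z_{Q_L}(B)\to f(B):=\inf_\ell\ \ell^{-2}\,\E\log Z_{Q_\ell}(B)\qquad\text{in }L^1 .
\end{equation}
The function $f$ is convex and its subgradients lie in $\triangle$.

\smallskip
{\it Step 1: $\Phi\le f$.}
Let $M$ be the matrix formed by the rows $v_x$, $x\in Q_L$, of $K_B$. Apply Jensen's inequality to the spectral measure of each eigenvector of $MM^T$ with respect to $K_BK_B^T$. This gives $2L^2\Phi_\eta\le\E\log\det(\eta^2+MM^T)$. By the Cauchy--Binet formula, $\det MM^T\le\widetilde Z^2$, where $\widetilde Z$ is the total weight of all configurations on $Q_L$. Hence $L^2\Phi\le\E\log\widetilde Z$.

Let $\ell$ divide $L$, and cut $Q_L$ into squares $Q$ of side $\ell$. Only $L^2+2L$ black vertices are available, so a configuration on $Q_L$ is complete on all but at most $2L$ of these squares. Thus $\widetilde Z\le e^{C_\ell L\log L}\prod_QZ_Q$. Letting $L\to\infty$ gives $\Phi\le\ell^{-2}\E\log Z_{Q_\ell}$.

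\smallskip
{\it Step 2: upper bound.}
We have $2\log|\det K_B(p)|\le\log\det(\eta^2+K_B(p)K_B(p)^*)$. Averaging over unimodular $p$ bounds $\Phi^L(B)$ by the mean over $x\in Q_L$ of the diagonal entries of $\frac12\log(\eta^2+K_BK_B^T)$, computed for the periodized weights. By polynomial approximation and the ergodic theorem, this mean tends to $\Phi_\eta(B)$ in $L^1$.

\smallskip
By~\eqref{mahler}, it remains to prove that
\begin{equation}\label{lower}
L^{-2}\log Z^{\mathrm{tor}}_L(B)\ge f(B)-o(1)\qquad\text{in probability}
\end{equation}
at every point $B$ where $f$ is differentiable. Indeed, all functions involved are convex with gradients in $\triangle$, so~\eqref{lower} extends to all $B$. Together with Steps 1 and 2 it gives $\Phi=f$ and the stated convergence. Fix such a $B$, and put $s=\nabla f(B)$ and $s_0=1-s_1-s_2$.

\smallskip
{\it Step 3: local densities.}
Let $\nu_L$ be the probability measure on complete configurations on $Q_L$, proportional to their weight. Cut $Q_L$ into $m^2$ rectangles with sides $L/m+O(1)$. Let $N_j(Q)$ be the number of edges of type $j$ in the restriction to one of these rectangles, $Q$. For $j=1,2$ and real $\theta$, subadditivity and~\eqref{sub} give
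\[
\nu_L\bigl[e^{\theta N_j(Q)}\bigr]\le\frac{Z_Q(B+\theta e_j)\prod_{Q'\ne Q}Z_{Q'}(B)}{Z_{Q_L}(B)}
=\exp\Bigl(|Q|\bigl(f(B+\theta e_j)-f(B)\bigr)+o(L^2)\Bigr)
\]
in probability. Fix $\varepsilon>0$ and take $m=\lceil1/\varepsilon\rceil$. Call a complete configuration \emph{typical} if $|N_j(Q)-s_j|Q||\le\varepsilon|Q|$ for all $j$ and $Q$. By Chernoff's bound with small $\theta$ of either sign, typical configurations carry at least half of $Z_{Q_L}$, with probability tending to one.

\smallskip
{\it Step 4: $s$ is in the interior of $\triangle$.}
The \emph{height function} $h$ of a complete configuration is the integer primitive, on $[1,L]^2$, of its indicator minus the indicator of the edges of type $0$. Height functions are exactly the integer functions whose increments along dual edges of types $0,1,2$ lie in $[-1,0]$, $[0,1]$, $[0,1]$. This class is closed under maxima and minima. It contains the integer part of every real function with increments in these intervals.

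Choose $s'\in L^{-1}\Z^2$ within $1/L$ of $s$ and put $h_0(y)=s_2'y_1-s_1'y_2$. For a typical configuration, the averages of $h-h_0$ over opposite sides of each rectangle $Q$ differ by $O(\varepsilon L/m)$, and its oscillation on $Q$ is $O(L/m)$. So, after a shift by an integer, $|h-h_0|\le C\varepsilon L$.

Let $d(y)$ be the distance from $y$ to the complement of $[1,L]^2$. For a small $c=c(s)>0$, the functions $h^\pm=\lfloor h_0\pm cd\rfloor$ are height functions. Hence so is
\[
h'=\max\bigl(h^-,\min(h,h^+)\bigr),
\]
which we extend to $[0,L]^2$ by $\lfloor h_0\rfloor$. It equals $\lfloor h_0\rfloor$ on the boundary, so it defines a dimer cover of the torus. It equals $h$ at distance more than $C'\varepsilon L$ from the boundary. The map $h\mapsto h'$ therefore changes weights by a factor $e^{O(\varepsilon L^2)}$ and is at most $e^{O(\varepsilon L^2)}$-to-one. Since $\varepsilon$ is arbitrary, \eqref{lower} follows.

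\smallskip
{\it Step 5: $s_j=0$ for some $j$.}
The edges of the other two types form parallel zigzag lines. Cut these lines into segments with $n$ white vertices each. Consider a segment away from the boundary of $Q_L$ that touches no dimer of type $j$. Each black vertex between two of its white vertices is matched to exactly one of them, so all its white vertices use the same type. Let $\Pi,\Pi'$ be the weights of these two options.

In a typical configuration all but $2\varepsilon L^2+O(L)$ segments are of this kind. So typical configurations have total weight at most $e^{\kappa(\varepsilon)L^2+o(L^2)}\prod(\Pi+\Pi')$, where the product is over segments and $\kappa(\varepsilon)\to0$ as $\varepsilon\to0$ for fixed $n$. Hence $f(B)\le n^{-1}\E\log(\Pi+\Pi')$. Let $n\to\infty$ and use ergodicity along the lines. We obtain
\[
f(B)\le\max_{j'}\bigl(B_{j'}+\E\log t_{j'}(0)\bigr).
\]
The three covers of the torus that use a single type of edge now give~\eqref{lower}.
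\end{proof}

The proof shows that $\Phi$ is the quenched free energy of the dimer model. Counting covers of the torus and using~\eqref{mahler}, we get
\begin{equation}\label{growth}
\bigl|\Phi^L(B)-\max_jB_j\bigr|\le C,\qquad\bigl|\Phi(B)-\max_jB_j\bigr|\le C ,
\end{equation}
where $C$ depends only on $\beta$.

\subsection{Proof of Theorem~\ref{th-metal}}
By Lemma~\ref{hessian} the functions $\Phi_\eta$ are convex. They decrease to the finite function $\Phi$, so they converge locally uniformly, and $\sigma_\eta(B)\,dB\to D^2\Phi$ vaguely. By Lebesgue's differentiation theorem, the limit~\eqref{sigma} exists almost everywhere and is the pointwise Hessian of $\Phi$.

After rescaling, Proposition~\ref{MAbound} reads
\begin{equation}\label{MAL}
\MA(\Phi^L)(U)\le\pi^{-2}\,|U\cap L^{-1}\Am| .
\end{equation}
By Proposition~\ref{conv}, $\MA(\Phi^L)\to\MA(\Phi)$ vaguely in probability. So $\MA(\Phi)$ is absolutely continuous with density at most $\pi^{-2}$, and this density is $\det\sigma$. By~\eqref{growth}, the set $\partial\Phi(\R^2)$ lies between $\triangle$ and its interior. Hence the total mass of $\MA(\Phi)$ is $|\triangle|=1/2$.

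For $t\equiv1$ the free energy is the Ronkin function of $1+z+w$. Its amoeba is the closure of $\Met_0$, which has area $\pi^2/2$, see~\cite{PR}. So its Monge--Amp\`ere measure has density $\pi^{-2}$ on $\Met_0$ and zero elsewhere. In general $\Phi$ differs from this function by at most $\beta$, by~\eqref{sub}. Since $\Met_0$ is open, $\int_{\Met_0}\det\sigma\to1/2$ as $\beta\to0$. Together with the upper bound and the sum rule, this gives the convergence in $L^1$. \qed

\subsection{Proof of Theorem~\ref{th-point}}
1. Let $q_L(B)=\PP[0\in\operatorname{spec}\Ham_B^L]$, and let $\psi\ge0$ be continuous with compact support. By~\eqref{spec}, \eqref{MAL} and Fatou's lemma,
\[
\pi^2\int\psi\det\sigma\,dB=\pi^2\lim_{n}\E\int\psi\,d\MA(\Phi^{L_n})
\le\limsup_n\int\psi\,q_{L_n}\,dB\le\int\psi\,\limsup_nq_{L_n}\,dB .
\]

2. Assume~\eqref{AMbound} at $B$. We show that $\Phi$ is affine near $B$, so that $\sigma(B)=0$. By tightness, the pair $(t,\Gr_\eta)$ converges in law along a sequence $\eta\to0$ to a stationary pair $(t,\Gr)$. The kernel $\Gr$ satisfies~\eqref{AMbound} and $K_B\Gr(\cdot,v)=\delta_v$. Put $\mu'=\mu/(2\gamma)$ and
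\[
m(v)=1+\sup_u e^{\mu'|x(u)-x(v)|}|\Gr(u,v)|,\qquad
A_{B'}(u,v)=e^{B'\cdot(x(v)-x(u))}\,\frac{\Gr(u,v)}{m(v)} .
\]
Then $\E\,m(v_0)^\gamma<\infty$. For $|B'|<\mu'$ the kernel $A_{B'}$ decays exponentially with deterministic constants, and $K_{B+B'}A_{B'}$ is the multiplication by $1/m$.

Identify both $u_x$ and $v_x$ with $x$. For a bounded stationary operator $A$ on $\ell^2(\Z^2)$, let
\[
\Lambda(A)=\lim_{\eta\downarrow0}\tfrac12\,\E\langle\delta_0,\log(\eta^2+AA^*)\delta_0\rangle .
\]
This is the logarithm of the Fuglede--Kadison determinant, and $\Lambda(AA')=\Lambda(A)+\Lambda(A')$, see~\cite{FK}. Hence
\[
\Phi(B+B')+\Lambda(A_{B'})=-\E\log m(v_0),
\]
a finite constant. For the restriction of $A_{B'}$ to a finite box, the Cauchy--Binet formula writes $\det(\eta^2+A_{B'}A_{B'}^*)$ as a sum of exponentials of linear functions of $B'$, with nonnegative coefficients. Its logarithm is thus convex in $B'$. Letting the box grow and then $\eta\to0$, we see that $\Lambda(A_{B'})$ is convex. So $\Phi$ is both convex and concave near $B$. \qed

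\section{Independent weights and the proof of Theorem~\ref{th-strict}}\label{S5}

Equality in Theorem~\ref{th-metal} on a set of positive measure would force a positive fraction of the holes of the amoeba to be very small. We show that this is too unlikely. The reason is that the areas of the holes are action variables of a symplectic structure, whose volume is comparable to the Lebesgue measure on the logarithms of the weights.

\subsection{Spectral data}
Let the weights be $L\Z^2$-periodic with $L\ge3$, and let $\xi\in\R^{3L^2}$ be the vector of their logarithms. Let $\mathcal N$ be the set of lattice points in the interior of $L\triangle$. It has $g=(L-1)(L-2)/2$ elements. We use the following results of Kenyon and Okounkov~\cite{KO}, valid for almost every $\xi$.
\begin{enumerate}
\item[$\rhd$] The projective closure of $\Cu$ is a smooth Harnack curve of degree $L$ and genus $g$. For each $k\in\mathcal N$ it has a real oval, which $\Log$ maps onto the boundary of a bounded component $O_k$ of $\R^2\smallsetminus\Am$. On this \emph{hole} $\nabla R=k$. We put $a_k=|O_k|$.
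\item[$\rhd$] The oval contains exactly one point $p_k$ at which the discrete holomorphic function $G_k$ with multipliers $p_k^{-1}$ vanishes at $v_0$. The curve, the points $p_k$, and an ordering of the $L$ points of the curve on each of the three coordinate lines determine the weights up to a gauge transformation.
\item[$\rhd$] A Harnack curve is determined by its points on the coordinate lines and by the areas $a_k$.
\end{enumerate}
Write $\Log p_k=(X_k,Y_k)$. The point $p_k$ is a semialgebraic function of the weights, so $X_k$ and $Y_k$ are smooth outside a closed null set. We work outside this set.

\subsection{Primitives and the Poisson bracket}
For periodic flows, put
\[
\{\phi,\phi'\}=\frac12\Bigl(\sum_u[\phi,\phi']_u-\sum_v[\phi,\phi']_v\Bigr),
\]
where the sums run over the black and the white vertices of the torus. Up to normalization this is the bracket of Goncharov and Kenyon~\cite{GK}. Proposition~\ref{bracket} below is a form of the theorem that the spectral transform is a Poisson map, see~\cite{GI}. We prove the version we need by computing areas under primitives.

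\begin{lemma}\label{support}
Let $G\ne0$ be discrete holomorphic everywhere, and let $F\ne0$ be discrete holomorphic away from the translates of $v_0$ by $L\Z^2$. If both have periodic supports, then $FG\ne0$.
\end{lemma}

\begin{proof}
Let $S_G$ and $S_F$ be the graphs formed by the edges incident to the two supports. If $FG=0$, they have no common vertex.

Fix a type $j$. If $G(v_x)\neq0$, then the equation at $u_{x+e_j}$ gives $G(v_{x+e_j-e_{j'}})\ne0$ for some $j'\ne j$. Iterating, we find in $S_G$ a closed path on the torus whose homology class is nonzero and lies in the cone spanned by the two vectors $e_j-e_{j'}$. No line through the origin meets all three of these cones away from the origin. So $S_G$ contains two closed paths with independent classes.

A closed path on the torus that avoids both of them is contractible. Hence each component of $S_F$ in the plane projects injectively to the torus. It is thus finite and contains at most one translate of $v_0$. Let $F'$ be the restriction of $F$ to one component. Then $KF'$ is nonzero at one vertex at most. But the indices of the white neighbours of the support of $F'$ have a convex hull with at least three corners. At each corner $KF'$ consists of a single nonzero term, a contradiction.
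\end{proof}

\begin{prop}\label{bracket}
The gradients $\nabla X_k,\nabla Y_k$ with respect to $\xi$ are periodic flows. One has $\{\nabla X_k,\nabla Y_k\}=\pm1$, and all brackets between gradients with different indices vanish.
\end{prop}

\begin{proof}
Let $\mathcal F_k$ be the space of real functions with multipliers $p_k$ that are discrete holomorphic away from the translates of $v_0$. Since $G_k(v_0)=0$, the rows of $K(p_k)$ other than $v_0$ are linearly dependent. So $\dim\mathcal F_k\ge2$.

Differentiate the equation $G_k^TK(p_k)=0$ with respect to $\xi$, and apply the result to $F\in\mathcal F_k$. The term containing $dG_k$ disappears, because $G_k(v_0)$ is identically zero. We obtain
\[
FG_k=-J_1(F)\,\nabla X_k-J_2(F)\,\nabla Y_k ,
\]
where $J_1$ and $J_2$ are the sums of $FG_k$ over the edges that carry the factors $z$ and $w$ in $K(z,w)$. Up to sign and order, these are the two periods of the primitive of $FG_k$. By Lemma~\ref{support} the map $(J_1,J_2)$ is injective on $\mathcal F_k$, hence bijective. So $\nabla X_k$ and $\nabla Y_k$ are of the form $FG_k$ with $F\in\mathcal F_k$, and with $(J_1,J_2)$ equal to $(-1,0)$ and $(0,-1)$.

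Now let $F\in\mathcal F_k$ and $F'\in\mathcal F_l$. The crossed products $F'G_k$ and $FG_l$ are flows too, since both $G_k$ and $G_l$ vanish at $v_0$. Exchanging $F$ and $F'$ preserves $[FG_k,F'G_l]_a$ at a black vertex and reverses its sign at a white vertex. By~\eqref{area},
\begin{equation}\label{crossed}
\{FG_k,F'G_l\}=\int_{[0,L]^2}dH\wedge dH',
\end{equation}
where $H$ and $H'$ are primitives of $F'G_k$ and $FG_l$.

If $k=l$, the right-hand side is the determinant of the periods, which gives the value $\pm1$. If $k\ne l$, then by Lemma~\ref{mult} we may take $H$ and $H'$ with the multipliers $p_l/p_k$ and $p_k/p_l$. The form $H\,dH'$ is then periodic, and the integral vanishes by Stokes' theorem.
\end{proof}

\subsection{The law of the areas of the holes}

\begin{prop}\label{density}
In the setup of Theorem~\ref{th-strict} there is a constant $C$ such that, for all $L\ge3$ and all Borel sets $E\subset\R_+^{\mathcal N}$, the periodized weights satisfy
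\[
\PP\bigl[(a_k)_{k\in\mathcal N}\in E\bigr]\le C^{L^2}|E| .
\]
\end{prop}

\begin{proof}
Real periodic flows form a subspace of $\R^{3L^2}$ of dimension $L^2+1$. Its orthogonal complement consists of the gauge transformations. Each of the $3L$ zigzag lines on the torus carries a flow with alternating values $\pm1$. Every edge lies on two such lines, so these flows satisfy exactly one linear relation. Let $V$ be their orthogonal complement in the space of flows. Then $\dim V=L^2+1-(3L-1)=2g$.

If $\phi$ is a zigzag flow, then $[\phi,\phi']_a$ is supported on its line, where it equals, up to a global sign, the sum of $\phi'$ over the two edges of the line at $a$. Hence $\{\phi,\phi'\}=0$ for every $\phi'$. So the projections of the gradients $\nabla X_k,\nabla Y_k$ to $V$ have the brackets given by Proposition~\ref{bracket}. Also $|\{\phi,\phi'\}|\le\|\phi\|_2\|\phi'\|_2$, so the bracket has determinant at most one on $V$. It follows that the Jacobian of $(X_k,Y_k)_{k\in\mathcal N}$ along $V$ is at least one in absolute value.

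Write $\xi=\xi'+\xi''$ with $\xi'\in V$ and $\xi''\in V^\perp$, and fix a generic $\xi''$. Normalize the constant term of $P$ to be one. The part of $P$ on a side of $L\triangle$ is a product over zigzag lines. So the boundary coefficients of $P$ depend only on the alternating products of weights along these lines, hence only on $\xi''$. Let $c=(c_l)_{l\in\mathcal N}$ be the remaining coefficients.

Let $\mathcal X$ be the manifold whose points consist of a smooth Harnack curve with these boundary coefficients and one point on each of its $g$ ovals. Equip it with the volume $|\bigwedge_kdX_k\wedge dY_k|$. The map from $\xi'$ to its spectral data in $\mathcal X$ is at most $(L!)^3$-to-one, and we have shown that it does not decrease volume.

We claim that the part of $\mathcal X$ where $(a_k)\in E$ has volume at most $|E|$. The forms
\[
\omega_l=\frac{z^{l_1}w^{l_2}}{wP_w}\,\frac{dz}{z},\qquad l\in\mathcal N,
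\]
are a basis of holomorphic differentials on the curve. Differentiating $P(p_k)=0$ gives $dX_k\wedge dY_k=-\sum_l\omega_l(p_k)\wedge dc_l$. So the volume form is $\pm\det[\omega_l(p_k)]\wedge dc$. In the same way, $\partial a_k/\partial c_l$ is the integral of $\omega_l$ over the $k$-th oval, suitably oriented.

A nonzero real combination of the $\omega_l$ has $2g-2$ zeros, and it has an even number of zeros on each oval. It therefore cannot vanish on all $g$ ovals. So $\det[\omega_l(p_k)]$ has a constant sign on the product of the ovals. Integrating over this product gives $|\det(\partial a/\partial c)|\,dc$. Since $c\mapsto(a_k)$ is injective, the claim follows.

Thus the set of $\xi'$ with $(a_k)\in E$ has measure at most $(L!)^3|E|$. The vector $\xi''$ lies in a ball of radius $\sqrt3\,\beta L$ in a space of dimension between $2L^2$ and $3L^2$, and this ball has volume at most $C^{L^2}$. Finally, the density of $\xi$ is at most $C^{L^2}$.
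\end{proof}

\subsection{Proof of Theorem~\ref{th-strict}}
Suppose that the statement fails. Then there is a compact set $A$ with $|A|>0$, at every point of which $\Phi$ has a Hessian of determinant $\pi^{-2}$. The set $S=\nabla\Phi(A)$ is compact and $|S|=\MA(\Phi)(A)=|A|/\pi^2>0$. For $s\in S$ the function $\Phi(B)-s\cdot B$ has a unique minimizer, which lies in $A$. In particular, $S$ lies in the interior of $\triangle$.

Fix $\varepsilon>0$ and a bounded open set $U\supset A$ with $|U\smallsetminus A|\le\varepsilon$. By compactness, there are $\delta>0$ and an open set $S'$ with $S\subset S'\subset\triangle$ such that, for $s\in S'$, the minimum of $\Phi(B)-s\cdot B$ on $\partial U$ exceeds its minimum on $A$ by at least $3\delta$. With probability tending to one,
\[
\sup_{\overline U}|\Phi^L-\Phi|\le\delta\qquad\text{and}\qquad\pi^2\MA(\Phi^L)(U)\ge|A|-\varepsilon .
\]
On this event, by convexity, all minimizers of $\Phi^L(B)-s\cdot B$ with $s\in S'$ lie in $U$. So $L^{-1}O_k\subset U$ whenever $k/L\in S'$. By~\eqref{MAL},
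\begin{equation}\label{small}
\sum_{k/L\in S'}a_k\le L^2\,|U\smallsetminus L^{-1}\Am|\le2\varepsilon L^2 .
\end{equation}
For large $L$ this sum has at least $|S|L^2/2$ terms.

We also need a rough bound on the other holes. For $s=k/L$ put $d_k=\min(s_0,s_1,s_2)$. If $B\in L^{-1}O_k$, then $\Phi^L(B)-s\cdot B\le\Phi^L(0)$. By~\eqref{growth} this gives $\sum_js_j(\max_{j'}B_{j'}-B_j)\le C$, so $|B|\le C/d_k$. The holes are disjoint, hence those with $d_k\ge2^{-n}$ have total area at most $C4^nL^2$. Summing over $n$, we get
\[
\sum_kd_k^3a_k\le CL^2 .
\]

Put $\lambda_k=d_k^3+\varepsilon^{-1}\mathbf 1[k/L\in S']$. We have shown that, with probability tending to one, $(a_k)$ lies in the set
\[
E=\Bigl\{a\in\R_+^{\mathcal N}:\ \sum_k\lambda_ka_k\le C_1L^2\Bigr\}.
\]
Since $\sum_k\log(1/d_k)\le CL^2$,
\[
|E|\le e^{C_1L^2}\int_{\R_+^{\mathcal N}}e^{-\sum\lambda_ka_k}\,da=e^{C_1L^2}\prod_k\lambda_k^{-1}\le e^{C_2L^2}\,\varepsilon^{|S|L^2/2}.
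\]
The constants $C_1,C_2$ do not depend on $\varepsilon$. For small $\varepsilon$, Proposition~\ref{density} shows that the probability of $(a_k)\in E$ tends to zero, a contradiction. The statement on the area of $\Met$ now follows from the sum rule. \qed

\section{Surface tension of the dimer model with random weights}\label{S6}

The quenched surface tension is the Legendre transform of the free energy,
\[
\tau(s)=\sup_B\bigl(s\cdot B-\Phi(B)\bigr),\qquad s\in\triangle .
\]
For periodic potentials, strict convexity of the surface tension goes back to Sheffield~\cite{Sh}, who proved it by cluster swapping. Here it comes with a lower bound that does not depend on the weights.

\begin{proof}[Proof of Corollary~\ref{cor-dimers}]
Let $S$ be a compact subset of the interior of $\triangle$ and put $U=\partial\tau(S)$. Then $S\subset\partial\Phi(U)$. By the proof of Theorem~\ref{th-metal},
\[
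|S|\le\MA(\Phi)(U)\le\pi^{-2}|U|=\pi^{-2}\MA(\tau)(S).
\]
This is the stated inequality. Strict convexity follows from the last fact in Section~\ref{convex}.

In the setup of Theorem~\ref{th-strict}, consider the set of $B$ at which $\Phi$ is not twice differentiable, or has a Hessian whose determinant is outside $(0,\pi^{-2})$. This set is null for $\MA(\Phi)$, so its image under $\partial\Phi$ has Lebesgue measure zero. Every other slope in the interior of $\triangle$ is of the form $\nabla\Phi(B)$ with $0<\det D^2\Phi(B)<\pi^{-2}$. At such a slope $D^2\tau=(D^2\Phi(B))^{-1}$, and hence $\det D^2\tau>\pi^2$.
\end{proof}

\end{document}
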